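# Gomory–Hu trees of weighted hypergraphs in almost-linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute minimum cuts between all pairs of vertices of a hypergraph of size $p$ in randomized time $p^{1+o(1)}$. The rank is arbitrary and the weights are polynomially bounded integers. We also compute a global minimum cut of such a hypergraph deterministically in time $p^{1+o(1)}$, using $O(\log^2 p)$ maximum flows. Both bounds are optimal up to the $o(1)$. The algorithms use neither expander decompositions nor tree packings.

## 1. Introduction

Let $H=(V,E,w)$ be a hypergraph with $n$ vertices, positive integer weights and size $p=n+\sum_e|e|$. A set $X$ *splits* a set $A$ if $A$ meets both $X$ and $V\setminus X$. Let $\delta(X)$ be the set of hyperedges split by $X$, and let $f(X)=w(\delta(X))$.

Each edge of a tree on $V$ defines a bipartition of $V$, its *fundamental cut*. Weight the edge by the $f$-value of that cut. The tree is a *Gomory–Hu tree* if, for all $s\ne t$, a lightest edge on the $s$–$t$ path defines a minimum $s$–$t$ cut of $H$. Such a tree exists because $f$ is symmetric and submodular [GH61, GR95].

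### Previous work

**Global minimum cut.** Vertex orderings give deterministic time $\tilde O(pn)$ [KW96, Q98, MW00]. Chekuri and Xu [CX18] obtain $O(p+\lambda n^2)$ for unweighted hypergraphs of connectivity $\lambda$. Beideman, Chandrasekaran, Mukhopadhyay and Nanongkai [BCMN20] improve this for simple hypergraphs of constant rank and large connectivity.

Isolating cuts [LP20, AKT21] give a randomized reduction to polylogarithmically many maximum flows [CQ21, MN21], and hence randomized time $p^{1+o(1)}$. For graphs, Li and Panigrahi [LP20] derandomize this reduction using expander decompositions. To my knowledge, $\tilde O(pn)$ has remained the best deterministic bound for general weighted hypergraphs.

**All pairs.** The classical algorithm uses $n-1$ maximum flows, so it takes time $np^{1+o(1)}$. For weighted graphs with $m$ edges, the time was reduced to $\tilde O(n^2)$ [AKL+22] and then to $m^{1+o(1)}$, first with randomization [ALPS23] and then without [AKL+25].

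The preprint [GKYY25] states a reduction to polylogarithmically many maximum flows for *unweighted* graphs and hypergraphs. With weights, its stated bound is $\tilde O(n^2)$ already for graphs. We do not use it. I know of no earlier almost-linear bound for weighted hypergraphs.

### Results

**Theorem 1.** A Gomory–Hu tree of a hypergraph of size $p$, with integer weights at most $p^{O(1)}$, can be computed with high probability in time $p^{1+o(1)}$.

**Theorem 2.** Let $T\subseteq V$ with $|T|\ge2$. A minimum-weight cut that splits $T$ can be found deterministically with $O(\log^2|T|)$ maximum flows in networks of size $O(p)$, plus $O(p\log^2p)$ time. In particular, with weights at most $p^{O(1)}$, a global minimum cut can be found deterministically in time $p^{1+o(1)}$.

In a graph with terminal set $U$, the *element connectivity* of two terminals is the least weight of a set of edges and non-terminal vertices whose removal separates them.

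**Corollary 3.** In an $m$-edge graph with polynomially bounded integer weights, a Gomory–Hu tree on $U$ for element connectivity can be computed with high probability in time $m^{1+o(1)}$.

Pettie, Saranurak and Yin [PSY22] gave a $(1+\varepsilon)$-approximate tree. The unweighted case of Corollary 3 is Conjecture 2.5 of Huang, Long, Saranurak and Wang [HLSW23]. That case would also follow from the statement in [GKYY25].

The algorithm of Theorem 1 is Monte Carlo, and its $o(1)$ tends to zero slowly. The reduction loses a factor $p^{O(\eta)}$, where $\eta\approx(\log\log\log p)^{-1/4}$.

### Outline

Theorem 2 has a short proof, given in Section 3.

For Theorem 1 we solve Kolmogorov's *ordered cuts* problem [K22]. We group terminals into blocks so that each desired cut splits few blocks. A hyperedge of small weight can tie together many terminals that a cut separates arbitrarily, so the weight of the cut does not control how many blocks it splits.

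The main new tool is Lemma 6. It replaces $H$ by a hypergraph of small rank on the terminals. There, the number of relevant hyperedges split by a desired cut is bounded by a degree that we can compute. Section 5 uses this to form blocks, Section 6 computes ordered cuts, and Section 7 builds the tree.

## 2. Preliminaries

The cut function satisfies

$$f(A)+f(B)\ge f(A\cap B)+f(A\cup B),\tag{1}$$

$$f(A)+f(B)\ge f(A\setminus B)+f(B\setminus A).\tag{2}$$

**Flows.** We often regard a hyperedge $e$ as $w(e)$ *copies* of unit weight. A path alternates between vertices and copies. Paths are *disjoint* if they share no copy.

In Lawler's network [L73], a copy $e$ becomes a gadget: a unit arc $e^-\to e^+$, with infinite arcs $v\to e^-$ and $e^+\to v$ for each $v\in e$. Thus Menger's theorem holds, and one maximum flow finds the inclusion-minimal minimum cut between two vertex sets.

An integral maximum flow in a network with $m$ arcs and integer capacities at most $W$ can be computed deterministically in time $m^{1+o(1)}\log W$ [BCK+23]. The *cost* of an algorithm is its running time when a maximum flow on $m$ arcs is charged $m$.

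**Ordered cuts.** Suppose $V$ is linearly ordered. For a vertex $t$ other than the first, let $X_t$ be the inclusion-minimal minimizer of $f$ among sets whose first element is $t$. It is unique by (1), and

$$f(Y)>f(X_t)\qquad\text{whenever }t\in Y\subsetneq X_t.\tag{3}$$

These sets form a laminar family. Indeed, let $t<u$. If $u\in X_t$, then (1) gives $X_u\subseteq X_t$. Otherwise (2) shows that the two sets are disjoint.

A contracted set always takes the position of its first element.

**Torsos.** Represent a laminar family containing $V$ as a rooted tree whose leaves are the vertices. The *torso* at a member $S$ is obtained by contracting $V\setminus S$ and each child of $S$. Hyperedges of size one are dropped, and parallel ones may be merged.

**Lemma 4.** The torsos have total size $O(p)$ and can all be built in time $O(p\log p)$.

*Proof.* For a hyperedge $e$, consider the smallest subtree containing its vertices. The image of $e$ in the torso at $S$ has one vertex for each edge of this subtree at $S$. The nodes with at least two children in the subtree have total degree at most $3|e|$. List their images by sorting $e$ in depth-first order and taking lowest common ancestors.

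Every other image is a pair $\{S',V\setminus S\}$ with $S'$ a child of $S$. The total weight of this pair is $f(S')$ minus the weight of the listed images at $S$ that contain $S'$. All values $f(S')$ follow from subtree sums. ∎

## 3. Chains of cuts, and the proof of Theorem 2

The next lemma is the usual divide and conquer for parametric minimum cuts; compare [GGT89].

**Lemma 5.** Let $C_1,\dots,C_k$ be disjoint nonempty vertex sets. There are sets
$$V=U_1\supset U_2\supset\dots\supset U_{k+1}=\emptyset$$
such that $U_i$ minimizes $f$ among the sets that contain $C_i,\dots,C_k$ and avoid $C_1,\dots,C_{i-1}$. The *regions* $R_i=U_i\setminus U_{i+1}$ and the values $f(U_i)$ can be computed with $O(\log k)$ maximum flows of size $O(p)$.

*Proof.* Suppose $U_a\supset U_b$ are known, and let $i$ be a middle index. Let $S$ be optimal for $i$. By (1), so is $S\cap U_a$, and then so is $(S\cap U_a)\cup U_b$. We may therefore find $U_i$ after contracting $V\setminus U_a$ and $U_b$, keeping only the hyperedges that meet $U_a\setminus U_b$.

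At each depth of the recursion the sets $U_a\setminus U_b$ are disjoint. The instances thus have total size $O(p)$ and can be combined into one. Prefix sums give the values $f(U_i)$. ∎

*Proof of Theorem 2.* For $A\subseteq T$, put $g(A)=\min\{f(S):S\cap T=A\}$. This function is symmetric and submodular. We want its minimum $\lambda(T)$ over nonempty proper subsets of $T$.

Order $T=\{t_1,\dots,t_k\}$ arbitrarily, and apply Lemma 5 to the singletons.

Let $I$ be an inclusion-minimal set attaining $g(\{t_i\})$. Then (1) gives $I\subseteq U_i$, and (2) gives $I\cap U_{i+1}=\emptyset$. So $I\subseteq R_i$. Hence one more flow of size $O(p)$ finds a cut attaining $g(\{t_i\})$ for every $i$. Record the best of these cuts.

Now consider Edmonds' greedy vector
$$x(t_i)=g(\{t_1,\dots,t_i\})-g(\{t_1,\dots,t_{i-1}\})=f(U_{i+1})-f(U_i).$$
Let $T^+=\{t:x(t)>0\}$ and $T^-=\{t:x(t)<0\}$. We claim that if no singleton attains $\lambda(T)$, then $\lambda(T^+)=\lambda(T^-)=\lambda(T)$.

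Let $A$ be an inclusion-minimal nonempty proper subset attaining $\lambda(T)$, so $|A|\ge2$. Let $a$ and $b$ be its first and last elements. Submodularity and symmetry give
$$x(a)\ge g((T\setminus A)+a)-g(T\setminus A)=g(A-a)-g(A)>0,$$
$$x(b)\le g(A)-g(A-b)<0.$$
Each side of an optimal cut contains such a set $A$. That cut therefore splits both $T^+$ and $T^-$. Conversely, a cut that splits either set also splits $T$. This proves the claim.

Replace $T$ by the smaller of $T^+$ and $T^-$, and repeat while $|T|\ge2$. There are at most $\log_2|T|$ rounds. Every recorded cut splits the original $T$, and one of them is optimal. ∎

## 4. Reducing the rank

In Sections 4–6, $V$ is linearly ordered.

**Lemma 6.** Let $C_1,\dots,C_k$ be disjoint nonempty vertex sets, called *clusters*, numbered in the order of their first elements. Let $c\ge2$. At cost $O(cp\log p)$ one can compute a multiset $\mathcal S$ of vertex sets, given as $O(p)$ sets with multiplicities, with the following properties.

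Each member of $\mathcal S$ consists of between $2$ and $c$ vertices from distinct clusters. The number $\omega_j$ of members meeting $C_j$ is at most $w(E)$.

Let $t\in C_j$, and suppose that $X_t$ splits fewer than $c$ clusters. Call a member *bad for $t$* if it is split by $X_t$ and meets $C_j\cup\dots\cup C_k$. Then:

- (a) at most $11\omega_j$ members are bad for $t$;
- (b) if $\omega_j=0$, then $X_t$ meets no cluster other than $C_j$.

To prove this, take the regions $R_i\supseteq C_i$ from Lemma 5. For a copy $e$, let $\mathrm{lo}(e)$ and $\mathrm{hi}(e)$ be the least and greatest indices of regions that it meets. We process the regions in order. At step $i$, a copy is

- *internal* if $\mathrm{lo}=\mathrm{hi}=i$;
- *new* if $\mathrm{lo}=i<\mathrm{hi}$;
- *old* if $\mathrm{lo}<i\le\mathrm{hi}$;
- *expiring* if it is old and $\mathrm{hi}=i$.

We grow objects called *strands*. A strand has at most $c$ *pins*, which are vertices in distinct clusters. It also has a *body*, which is a connected set of copies. Different strands have disjoint bodies.

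The invariant before step $i$ is as follows. Each old copy *carries* its own strand. The body of that strand contains the carrier and covers the pins. The pins lie in $C_1,\dots,C_{i-1}$, and every copy in the body other than the carrier has $\mathrm{hi}<i$.

An old copy is *full* at step $i$ if its strand has $c$ pins at the start of the step. Otherwise it is *live*.

### 4.1 Routing in one region

**Claim 7.** At step $i$ there are a set $Y$ with $C_i\subseteq Y\subseteq R_i$, and paths with vertices in $R_i$, as follows.

1. Every new copy has one *feeder*, a path to one of its vertices. The feeder starts in $C_i$ or at an expiring copy. Each expiring copy starts at most one feeder.
2. Some live copies have one *leg*, a path from $C_i$ to one of their vertices.
3. The feeders and legs are disjoint and use only internal copies. Those that meet $Y$ start in $C_i$.
4. The number of copies in $\delta(Y)$ that are not full is at most the number of feeders and legs starting in $C_i$.
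5. Every live expiring copy that starts no feeder has a *closing path* to $C_i$. Closing paths use only internal, new and live expiring copies. Together they use each copy at most twice.

*Proof.* Build a network on $R_i$ with the gadgets of the internal copies. For each new copy $e$, add a node $e^-$ with infinite arcs from $e\cap R_i$ and a unit arc to a sink $z$. For each expiring copy $e$, add a source $e^+$ of supply one with infinite arcs to $e\cap R_i$. The vertices of $C_i$ are sources of unlimited supply.

Two flows exist in this network.

*(B) Some flow saturates all arcs into $z$.* By Menger's theorem, there are disjoint paths from $C_1\cup\dots\cup C_i$ to the later clusters that use all copies of $\delta(U_{i+1})$, exactly one per path. Follow the path through a new copy backwards, until it reaches $C_i$ or a copy that is not internal. Such a copy meets $R_i$ and avoids $U_{i+1}$, so it is expiring.

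*(F) Some flow sends one unit from every expiring copy to $C_i\cup\{z\}$.* Use the Menger paths for $\delta(U_i)$ in the same way, and follow them forwards. After an expiring copy, the first copy that is not internal meets $R_i$ and lies inside $U_i$. It is therefore new.

We build our flow in four phases.

1. Compute a maximum flow from $C_i$ to $z$. Let $Z$ be the set of nodes reachable from $C_i$ in the residual network.
2. Augment as much as possible from the live expiring copies to $z$.
3. Augment as much as possible from the full expiring copies to $z$.
4. For each live copy $e$ meeting $R_i$, add a node $e^*$ with infinite arcs from $e\cap R_i$ and a unit arc to a second sink $z'$. Augment as much as possible from $C_i$ to $z'$.

An augmenting path cannot enter a set that misses the sink and has no outgoing residual arc. Hence the flow after phase 3 is maximum for all sources together, and by (B) it saturates all arcs into $z$. For the same reason, phases 2 and 3 avoid $Z$. Phase 4 uses only $Z$ and the added nodes. So no flow ever enters $Z$, and $Z$ contains no source $e^+$.

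Decompose the flow into paths. Those ending at $z$ are the feeders, and those ending at $z'$ are the legs. A path from an expiring copy avoids $Z$, so it ends at $z$.

Let $Z'$ be the set of nodes reachable from $C_i$ in the final residual network, and let $Y=Z'\cap R_i$. Then $Y\subseteq Z$, and items 1–3 follow.

Every copy in $\delta(Y)$ that is not full contributes its own unit arc leaving $Z'$. This arc is $e^-\to e^+$ for an internal copy, $e^-\to z$ for a new copy, and $e^*\to z'$ for a live copy. These arcs are saturated, no flow enters $Z'$, and the only sources in $Z'$ are the vertices of $C_i$. This gives item 4.

For item 5, let $g$ be the flow after phase 2. Let $h$ be the part of the flow (F) that starts at live copies. Then $h-g$ is a flow in the residual network of $g$. It has supply one at each live expiring copy unused by $g$, and is conserved at all other nodes outside $C_i\cup\{z\}$. It therefore contains paths from these copies to $C_i\cup\{z\}$. None ends at $z$, since phase 2 was maximal. The later phases do not change which live expiring copies are used.

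These paths pass only through gadgets of the permitted copies. Each of $g$ and $h$ puts at most two units on the arcs between a gadget and $R_i$. So the paths cross each gadget at most twice in total. ∎

Update the strands as follows.

- A leg is added to the body of its copy's strand, and its start becomes a pin.
- A feeder from $C_i$ to a new copy $e$ creates a strand carried by $e$. Its body is the feeder together with $e$. Its only pin is the start of the feeder.
- A feeder from an expiring copy to $e$ passes that copy's strand to $e$. The feeder and $e$ are added to the body.
- The strand of any other expiring copy ends. If the copy is live and received no leg, the end of its closing path becomes a last pin. The closing path is not added to the body.

The invariant is preserved, and all strands have ended after step $k$. Let $\mathcal S$ be the multiset of their sets of pins.

A strand ends either with $c$ pins or with a pin in a cluster later than its first. So it has at least two pins. The strands with a pin in $C_j$ correspond to distinct copies that are new or old at step $j$. So $\omega_j\le w(E)$.

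### 4.2 Proof of (a) and (b)

Write $X=X_t$, and let $Y$ be the set from step $j$. Define three sets of copies, where "full" refers to step $j$:

- $F$ consists of the copies in $\delta(Y)$ that are not full;
- $I$ consists of the full copies in $\delta(Y)$ that are contained in $X$;
- $A$ consists of the copies in $\delta(X)$ that are disjoint from $Y$.

Distinct feeders and legs from $C_j$ give pins to distinct strands. Hence $|F|\le\omega_j$ by item 4.

A copy in $\delta(X\cap Y)\setminus\delta(X)$ is contained in $X$ and split by $Y$, so it lies in $F\cup I$. Also $A\subseteq\delta(X)\setminus\delta(X\cap Y)$. With (3), this gives

$$0\le f(X\cap Y)-f(X)\le\omega_j+|I|-|A|.\tag{4}$$

The first element of any cluster before $C_j$ precedes $t$, so it lies outside $X$. Hence $X$ meets fewer than $c$ of these clusters. The strand carried by a copy $e\in I$ therefore has a pin outside $X$.

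The body of this strand is connected and contains $e\subseteq X$. So before step $j$ it already contained another copy, split by $X$. That copy has $\mathrm{hi}<j$ and thus belongs to $A$. Choose one such copy for each $e\in I$, and call the resulting set $A_0$. Since bodies are disjoint, $|A_0|=|I|$. By (4),

$$|A\setminus A_0|\le\omega_j.\tag{5}$$

If $\omega_j=0$, then (4) and $|A|\ge|I|$ give $f(X\cap Y)=f(X)$. By (3), $X\subseteq Y\subseteq R_j$. This proves (b).

For (a), at most $\omega_j$ bad strands have a pin in $C_j$. Consider any other bad strand. It has a pin in a later cluster. So it did not have $c$ pins before step $j$, and it ends after step $j$. Its body and closing path together connect its pins, so one of them contains a copy $a\in\delta(X)$. We claim that $a\in F\cup(A\setminus A_0)$.

Suppose $a$ is in the body. By disjointness of bodies, $a$ is neither in $A_0$ nor full at step $j$. It is not contained in $Y$, since item 3 would then give the strand a pin in $C_j$. So $a\in F$ if $a$ meets $Y$, and $a\in A\setminus A_0$ otherwise.

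Suppose $a$ is on the closing path, built at a step $i>j$. Then $a$ meets $R_i$, so $a\notin A_0$ and $a\not\subseteq Y$. If $a$ avoids $Y$, then $a\in A\setminus A_0$. If $a$ meets $Y$, it is old at step $i$, and so it is live at step $i$ by item 5. It was therefore new or live at step $j$, and $a\in F$.

A copy lies in at most one body. It lies on at most four closing paths, two at step $\mathrm{lo}$ and two at step $\mathrm{hi}$. By (5), the number of bad strands is at most $\omega_j+5\cdot2\omega_j=11\omega_j$.

### 4.3 Implementation

Parallel copies of the same kind share one gadget, whose capacity is their number. The network at step $i$ then has size $O(|R_i|+\sum_e|e\cap R_i|)$, and these sizes sum to $O(p)$. Each phase is one maximum flow, with flow cycles removed. One further flow, with capacity two per permitted copy, finds closing paths.

Dynamic trees [ST83] remove cycles from a flow on $m$ arcs and decompose it into $O(m)$ paths with multiplicities in time $O(m\log m)$, reporting only the ends of each path. This suffices, because bodies are used only in the analysis.

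For each hyperedge we store its number of full copies and a balanced search tree of *bundles*. A bundle is a set of pins with a multiplicity, and represents that many strands on live copies.

A path of multiplicity $\mu$ acts on a segment of $\mu$ strands and creates $O(1)$ bundles. So there are $O(p)$ bundles in all. Moving a segment takes time $O(\log p)$. A bundle is visited individually only when it is created, when it gains a pin, and when it is output. It is output after the step in which it ends or reaches $c$ pins.

The total cost is $O(cp\log p)$. This proves Lemma 6. ∎

## 5. Forming blocks

Let $N$ be an upper bound on the size and the total weight of the hypergraph. We may assume that $N$ exceeds any absolute constant. Put
$$\eta=\frac1{\lceil(\log\log\log N)^{1/4}\rceil},\qquad \Lambda=\lceil N^{\eta^3}\rceil,\qquad c=\Lambda^2,\qquad \beta=\Lambda^{1/\eta},\qquad B=\beta^{1/\eta}.$$
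Then $\Lambda$ exceeds every fixed power of $\log N$, and $B\le N^{2\eta}$.

Let $L=\eta^{-3}+1$, so that $\Lambda^L>N$. Define
$$\theta_1=\tfrac14,\qquad \theta_{\ell+1}=(\eta\theta_\ell/100)^{2/\eta}.$$
We have $\log(1/\theta_{\ell+1})\le\eta^{-2}\log(1/\theta_\ell)$. Therefore
$$\log\log(1/\theta_{L+1})=O(\eta^{-3}\log(1/\eta))=o(\log\log\log N),$$
and so $\theta_{L+1}\ge1/\log N$.

**Lemma 8.** Let $T$ be a set of $r>B^2$ vertices, not containing the first vertex. At cost $O(Bp)$, and with probability $1-N^{-\omega(1)}$, one can find a number $\Gamma\ge\beta$ and disjoint *blocks* contained in $T$ such that:

1. there are at most $r/\Gamma$ blocks, each of size at most $B^2$;
2. the blocks cover at least $r/\Gamma^{3\eta}$ vertices;
3. for each covered vertex $t$, the set $X_t$ splits at most $\Gamma^{3\eta}$ blocks.

*Proof.* We maintain a family of disjoint clusters, initially the singletons of $T$. For a family of $k$ clusters covering $M$ vertices, define the potential
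$$\Phi=M\,(M/k)^\eta.$$
Initially $\Phi=r$, and always $\Phi\le N^2$. Put $b=22\Lambda\log^2N$. We show that every completed round has the following properties.

- It multiplies $\Phi$ by at least $1+\eta/(20\log N)$.
- It leaves all clusters of size at most $B^2$.
- For each vertex $t$ that remains covered, it increases the number of clusters split by $X_t$ by at most $b$.

There are thus at most $\log^3N$ rounds. Throughout, $X_t$ splits at most $b\log^3N<c$ clusters for each covered $t$, as Lemma 6 requires. A round has five steps.

**Step 1: select a subfamily.** Replace the family by a subfamily maximizing $\Phi$, found by sorting the clusters by size. From now on $k$ and $M$ refer to this subfamily. By maximality, if a fraction $\gamma$ of its clusters covers a fraction $h$ of its vertices, then

$$h\le\gamma^{\eta/(1+\eta)}\le\gamma^{\eta/2}.\tag{6}$$

If $M/k\ge\beta$, output the clusters with $\Gamma=M/k$. The three conclusions hold because $\Phi\ge r$ and $c\le\Gamma^{2\eta}$.

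Otherwise $\Phi\ge r$ implies $k\ge r/\beta^2$. Call a cluster *oversized* if it has more than $\beta^2$ vertices. There are fewer than $k/\beta$ such clusters.

**Step 2: choose a scale.** Apply Lemma 6 to the clusters that are not oversized.

Suppose at least $k/2$ clusters have $\omega=0$. Group these arbitrarily into blocks of between $B$ and $2B$ clusters, and output the blocks with $\Gamma=B$. They have size at most $2B\beta^2\le B^2$. They cover at least $k/2\ge r/\beta^3=r/\Gamma^{3\eta}$ vertices. Conclusion 3 follows from Lemma 6(b).

Otherwise at least $k/4$ clusters have $\omega\ge1$. Let $\ell$ be the largest index such that at least $\theta_\ell k$ clusters have $\omega\ge\Lambda^{\ell-1}$. Then $\ell\le L$. Write $\theta=\theta_\ell$ and $\tau=\Lambda^{\ell-1}$.

Call a cluster *heavy* if $\omega\ge\Lambda\tau$, and a *mover* if $\tau\le\omega<\Lambda\tau$. There are fewer than $\theta_{\ell+1}k$ heavy clusters, and hence at least $\theta k/2$ movers.

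**Step 3: sample.** Independently sample each listed set of $\mathcal S$, of multiplicity $\mu$, with probability $\min\{1,\mu\log^2N/\tau\}$. By Lemma 6(a) and Chernoff bounds, the following hold with probability $1-N^{-\omega(1)}$.

- Every mover meets a sampled set.
- If the cluster of $t$ is neither heavy nor oversized, at most $b$ sampled sets are bad for $t$.

Call a mover *adjacent* to a vertex $y$ if some sampled set contains $y$ and meets the mover. Scan the vertices $y$. Whenever at least $B$ unmarked movers are adjacent to $y$, mark them all and assign them to $y$. Afterwards, each vertex is adjacent to fewer than $B$ unmarked movers.

**Step 4: stop if many movers are marked.** Suppose at least half of the movers are marked. For each $y$, list the movers assigned to $y$ in increasing order of index. Cut the list into consecutive runs of between $B$ and $2B$ movers. Output the unions of the runs as blocks, with $\Gamma=B$. Conclusions 1 and 2 hold as in Step 2, since $\theta k/4\ge r/\beta^3$.

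For conclusion 3, fix a covered vertex $t\in C_j$. For each marked mover, fix a sampled set that witnesses its adjacency to its assigned vertex. Call the mover *irregular* if it is split by $X_t$ or its witness is bad for $t$. There are at most $c+cb$ irregular movers.

Consider a block of $y$ that is split by $X_t$ but has no irregular mover. It contains a mover inside $X_t$, whose index is necessarily at least $j$. The witness of this mover is not bad, so it is not split. Hence $y\in X_t$.

The block also contains a mover outside $X_t$. The witness of that mover is split but not bad, so it lies in $C_1\cup\dots\cup C_{j-1}$. Therefore that mover has index less than $j$, and $y$ lies in a cluster that precedes $C_j$ and is split by $X_t$.

There are at most $c\beta^2$ such vertices $y$. For each of them, at most one run contains both an index below $j$ and an index at least $j$. So $X_t$ splits at most $c+cb+c\beta^2\le\beta^3=\Gamma^{3\eta}$ blocks.

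**Step 5: merge.** Now at least $\theta k/4$ movers are unmarked. Choose a maximal collection of sampled sets, no two of which meet a common cluster. The clusters met by each chosen set form the *core* of a new group.

By maximality, every sampled set contains a vertex of a core cluster. Fix one such vertex as its *anchor*. Each unmarked mover outside the cores picks a sampled set that meets it, and joins the group of that set's anchor.

Merge each group into one cluster. Then delete all vertices that belonged to heavy or oversized clusters. We check the three properties of a round.

*Size.* A core has at most $c\beta^2$ vertices, and fewer than $B$ movers join through each of them. So a group has at most $c\beta^2(1+B\beta^2)\le B^2$ vertices.

*Split clusters.* Let $t\in C_j$ remain covered. Each group is connected by the sampled sets used to form it, and no set is used by two groups. Suppose $X_t$ splits a group but none of the clusters in it. Then one of the group's sets meets a cluster inside $X_t$ and a cluster outside $X_t$. The former cluster has index at least $j$, so the set is bad for $t$. There are at most $b$ such groups. Deleting vertices creates no split clusters.

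*Potential.* Every unmarked mover lies in a group of at least two clusters. So the number of clusters drops by at least $\theta k/8$. The heavy and oversized clusters make up a fraction at most $\theta_{\ell+1}+1/\beta\le2\theta_{\ell+1}$ of the family. By (6), the fraction of vertices deleted is at most $\eta\theta/50$. Hence $\Phi$ is multiplied by at least
$$(1-\eta\theta/50)^2\,(1+\eta\theta/8)\ge1+\eta\theta/20.$$

A round costs $O(c^2p\log p)$, so the total cost is $O(Bp)$. ∎

## 6. Computing ordered cuts

Let $D_1,\dots,D_k$ be disjoint blocks that avoid the first vertex. Contract each block. Let $S_i\subseteq V$ be the ordered cut of $D_i$ in the contracted hypergraph, with the contractions undone. The sets $S_i$, together with $V$, form a laminar family.

**Lemma 9.** Let $t\in D_j$, and suppose $X_t$ splits no block other than possibly $D_j$. Then $X_t\subseteq S_j$, and $X_t$ splits no set $S_i\subsetneq S_j$. Consequently, $X_t$ is the ordered cut of $t$ in the torso at $S_j$.

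*Proof.* Write $X=X_t$. The set $X\cup S_j$ splits no block and has the same first element as $D_j$. Hence $f(X\cup S_j)\ge f(S_j)$. By (1), $f(X\cap S_j)\le f(X)$, and (3) gives $X\subseteq S_j$.

Now let $S_i\subsetneq S_j$. Then $S_i\cap D_j=\emptyset$, so neither $S_i\cap X$ nor $S_i\setminus X$ splits a block.

If $D_i\subseteq X$, then $X\cup S_i$ has first element $t$. By (1), $f(S_i\cap X)\le f(S_i)$. The minimality of $S_i$ gives $S_i\subseteq X$.

If $D_i\cap X=\emptyset$, then $f(S_i\setminus X)\ge f(S_i)$. By (2), $f(X\setminus S_i)\le f(X)$. Then (3) gives $X\cap S_i=\emptyset$. ∎

For a set $T$ of *targets*, let $\pi(v)$ be the latest target $t\ne v$ with $v\in X_t$, if there is one. In the forest with parent function $\pi$, the subtree of a target $t$ is $X_t$.

**Theorem 10.** For any set $T$ that avoids the first vertex, the forest $\pi$ and the values $f(X_t)$ for $t\in T$ can be computed at cost $pN^{O(\eta)}$, with probability $1-N^{-\omega(1)}$.

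*Proof.* While more than $B^2$ targets remain, do the following.

1. Apply Lemma 8 to the remaining targets, obtaining blocks and a number $\Gamma$.
2. Colour the blocks independently and uniformly with $\lceil2\Gamma^{3\eta}\rceil$ colours.
3. For each nonempty colour class, contract its blocks and compute their ordered cuts $S_j$ recursively. Build the torsos. For each $t\in D_j$, compute its ordered cut in the torso at $S_j$ by one maximum flow. This is a *candidate* for $t$.
4. Perform steps 2 and 3 independently $\lceil\log^2N\rceil$ times. For each covered target, select a candidate of least value, breaking ties by least cardinality in $V$. Remove the covered targets from the set of remaining targets.

Finally, handle each remaining target by one maximum flow.

*Correctness.* Every candidate for $t$ has first element $t$. With probability at least $1/2$, no other block split by $X_t$ receives the colour of $t$'s block. In that case the candidate is $X_t$, by Lemma 9. So all selected candidates are correct with probability $1-N^{-\omega(1)}$.

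To obtain $\pi$, consider each colour class of each repetition. Label each torso vertex $x$ with the latest $t\ne x$ whose selected candidate comes from that torso and contains $x$. Push the labels down the laminar tree, keeping the latest. Then $\pi(v)$ is the latest label that $v$ receives from any class or from the final direct computations.

*Number of calls.* Put $\alpha=8\eta$. We show by induction that $r$ targets lead to at most $r^\alpha$ calls in total. This is clear for $r\le B^2$.

An iteration that begins with $r'$ targets makes at most $\Gamma^{4\eta}$ recursive calls, each with at most $r'/\Gamma$ targets. It therefore leads to at most $\Gamma^{-4\eta}(r')^\alpha$ calls in total. It removes at least $r'\Gamma^{-3\eta}$ targets. Since $\Gamma^\eta\ge\Lambda$, this is at most $(r')^{\alpha-1}/\Lambda$ calls per removed target. The total is at most
$$1+\frac1\Lambda\sum_{i=1}^r i^{\alpha-1}\le1+\frac{r^\alpha}{\alpha\Lambda}\le r^\alpha.$$

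*Cost.* Contraction increases neither size nor total weight. The torsos of one colour class have total size $O(p)$, and each is used for at most $B^2$ flows. So the work can be charged at $O(B^2p)$ per call. The total cost is $O(N^{8\eta}B^2p)=pN^{O(\eta)}$. We abort if this bound is exceeded. A union bound over the calls gives the stated probability. ∎

## 7. Building the Gomory–Hu tree

For graphs, Kolmogorov [K22] reduced Gomory–Hu trees to ordered cuts, using the random source of [AKT20] and the sampling of [LP21]. We give a version of that reduction for hypergraphs.

*Proof of Theorem 1.*

**Unique cuts.** Put $K=p^{10}$ and multiply all weights by $nK$. Join a fixed vertex to every other vertex by an edge of independent uniform weight in $\{1,\dots,K\}$. Every minimum $s$–$t$ cut of the new hypergraph is a minimum $s$–$t$ cut of $H$. By the isolation lemma [MVV87], a given pair has a unique minimum cut with probability at least $1-n/K$.

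Assume that all pairs do. Take $N=p^{O(1)}$ to bound all sizes and the total weight. Fix a Gomory–Hu tree $\mathcal T$ of the new hypergraph. With the original cut values, it is also a Gomory–Hu tree of $H$. The minimum cuts between pairs are exactly the fundamental cuts of $\mathcal T$.

We maintain a laminar family of known fundamental cuts. Removing their edges divides $\mathcal T$ into *parts*. The torso of a part $Q$ contracts each subtree hanging from $Q$. It preserves the unique minimum cut between any two vertices of $Q$.

In each phase, build all torsos by Lemma 4. In each part $Q$ with $|Q|\ge2$, choose $s\in Q$ uniformly at random and work in the torso of $Q$.

For $t\in Q-s$, let $M_t$ be the side containing $t$ of the minimum $s$–$t$ cut, and let $\lambda(t)=f(M_t)$. These sets are laminar. The tree $\mathcal T$ shows that if $y\in M_t\cap Q$, then $M_y\subseteq M_t$ and $\lambda(y)\le\lambda(t)$. If the two values are equal, then $M_y=M_t$.

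**Finding the values $\lambda(t)$.** Keep upper bounds $u(t)$, initially infinite. Repeat the following $\lceil\log^3N\rceil$ times.

1. Choose $i$ uniformly from $\{1,\dots,\lceil\log_2|Q|\rceil+1\}$. Sample each vertex of $Q-s$ with probability $2^{-i}$.
2. Order the torso with $s$ first, then the sample by non-increasing $u$, then all other vertices.
3. Apply Theorem 10 with the sample as targets. Lower each $u(v)$ to the least value of a computed cut containing $v$, if that value is smaller.

Fix $t$, and let $O=\{y\in M_t\cap Q:u(y)>\lambda(t)\}$. Call $y\in O$ *successful* if it is the only sampled vertex of $O\cap M_y$.

Suppose $y$ is successful. A vertex of $M_y$ preceding $y$ would be a sampled vertex of $O$, so there is none. Hence $X_y=M_y$, and all vertices of $O\cap M_y$ leave $O$. The sets $M_y$ of the successful vertices are disjoint.

A vertex $y\in O$ is successful with probability $\Omega(1/(|O\cap M_y|\log N))$. So each repetition removes an expected $\Omega(1/\log N)$ fraction of $O$. At the end, $O$ is empty with probability $1-N^{-\omega(1)}$, and then $u(t)=\lambda(t)$.

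**Finding the cuts.** Apply Theorem 10 once more, with $s$ first and then the targets $Q-s$ by non-increasing $\lambda$. If $t$ is the first vertex with a given set $M_t$, then no vertex of $M_t$ precedes $t$, and so $X_t=M_t$. Conversely, $f(X_t)=\lambda(t)$ implies $X_t=M_t$.

We thus obtain the laminar family of all the sets $M_t$. Add it to the known cuts. Each subtree hanging from $Q$ is reattached according to the smallest new set that contains its contracted vertex, or at $s$ if there is none.

**Number of phases.** The part $Q$ is replaced by $\{s\}$ and the classes of vertices with equal $M_t$. Call $t$ *large* if $|M_t\cap Q|>|Q|/2$. For each pair of vertices, at most one side of their minimum cut contains more than half of $Q$. So the expected number of large vertices is less than $|Q|/2$.

With probability at least $1/3$, there are at most $3|Q|/4$ large vertices. Every new part then has size at most $3|Q|/4$. After $\lceil\log^2N\rceil$ phases, all parts are singletons with probability $1-N^{-\omega(1)}$, and we have found $\mathcal T$.

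The torsos of a phase have total size $O(p)$. So the total cost is $pN^{O(\eta)}$, and the running time is $p^{1+o(1)}$. ∎

*Proof of Corollary 3.* Replace each non-terminal vertex $v$ by one vertex for each incident edge. Join these vertices by a hyperedge with the weight of $v$. The resulting hypergraph has size $O(m)$, and its minimum cuts between terminals are minimum element cuts. Compute its Gomory–Hu tree.

To obtain a tree on $U$, scan the tree edges by non-increasing weight. Contract an edge unless both of its current ends already contain a terminal. Each final node contains exactly one terminal.

Consider the last edge scanned on the path between two terminals. Each of its ends already contains a terminal: that end either extends to an endpoint of the path, or is incident to an edge that was left uncontracted. So this edge survives, and it is a lightest edge of the path. The contracted tree therefore retains a minimum cut for every pair of terminals. ∎

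## References

- [AKL+22] A. Abboud, R. Krauthgamer, J. Li, D. Panigrahi, T. Saranurak, O. Trabelsi. Breaking the cubic barrier for all-pairs max-flow: Gomory–Hu tree in nearly quadratic time. FOCS 2022.
- [AKL+25] A. Abboud, R. Kyng, J. Li, D. Panigrahi, M. Probst Gutenberg, T. Saranurak, W. Yuan, W. Yuan. Deterministic almost-linear-time Gomory–Hu trees. FOCS 2025.
- [AKT20] A. Abboud, R. Krauthgamer, O. Trabelsi. Cut-equivalent trees are optimal for min-cut queries. FOCS 2020.
- [AKT21] A. Abboud, R. Krauthgamer, O. Trabelsi. Subcubic algorithms for Gomory–Hu tree in unweighted graphs. STOC 2021.
- [ALPS23] A. Abboud, J. Li, D. Panigrahi, T. Saranurak. All-pairs max-flow is no harder than single-pair max-flow. FOCS 2023.
- [BCK+23] J. van den Brand, L. Chen, R. Kyng, Y. Liu, R. Peng, M. Probst Gutenberg, S. Sachdeva, A. Sidford. A deterministic almost-linear time algorithm for minimum-cost flow. FOCS 2023.
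- [BCMN20] C. Beideman, K. Chandrasekaran, S. Mukhopadhyay, D. Nanongkai. Faster connectivity in low-rank hypergraphs via expander decomposition. arXiv, 2020.
- [CQ21] C. Chekuri, K. Quanrud. Isolating cuts, (bi-)submodularity, and faster algorithms for connectivity. ICALP 2021.
- [CX18] C. Chekuri, C. Xu. Minimum cuts and sparsification in hypergraphs. SIAM J. Comput., 2018.
- [GGT89] G. Gallo, M. Grigoriadis, R. Tarjan. A fast parametric maximum flow algorithm and applications. SIAM J. Comput., 1989.
- [GH61] R. Gomory, T. C. Hu. Multi-terminal network flows. J. SIAM, 1961.
- [GKYY25] M. Probst Gutenberg, R. Kyng, W. Yuan, W. Yuan. A simple and fast reduction from Gomory–Hu trees to polylog maxflows. arXiv:2509.02520.
- [GR95] M. Goemans, V. Ramakrishnan. Minimizing submodular functions over families of sets. Combinatorica, 1995.
- [HLSW23] Z. Huang, Y. Long, T. Saranurak, B. Wang. Tight conditional lower bounds for vertex connectivity problems. arXiv:2212.00359.
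- [K22] V. Kolmogorov. OrderedCuts: a new approach for computing Gomory–Hu tree. arXiv:2208.02000.
- [KW96] R. Klimmek, F. Wagner. A simple hypergraph min cut algorithm. Technical report, FU Berlin, 1996.
- [L73] E. Lawler. Cutsets and partitions of hypergraphs. Networks, 1973.
- [LP20] J. Li, D. Panigrahi. Deterministic min-cut in poly-logarithmic max-flows. FOCS 2020.
- [LP21] J. Li, D. Panigrahi. Approximate Gomory–Hu tree is faster than $n-1$ max-flows. STOC 2021.
- [MN21] S. Mukhopadhyay, D. Nanongkai. A note on isolating cut lemma for submodular function minimization. arXiv, 2021.
- [MVV87] K. Mulmuley, U. Vazirani, V. Vazirani. Matching is as easy as matrix inversion. Combinatorica, 1987.
- [MW00] W.-K. Mak, D. F. Wong. A fast hypergraph min-cut algorithm for circuit partitioning. Integration, 2000.
- [PSY22] S. Pettie, T. Saranurak, L. Yin. Space complexity of vertex connectivity oracles. arXiv:2201.00408.
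- [Q98] M. Queyranne. Minimizing symmetric submodular functions. Math. Programming, 1998.
- [ST83] D. Sleator, R. Tarjan. A data structure for dynamic trees. J. Comput. Syst. Sci., 1983.
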